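\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remm}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\SR}{\mathcal{R}}
\newcommand{\SV}{\mathcal{V}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Bl}{B\ell}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cs}{\mathbin{\#}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}

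\begin{document}

\title[Summands and slice genus in the solvable filtration]
{Direct Summands and Slice Genus in the Solvable Filtration of the Knot
Concordance Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Write $\SC$ for the topological concordance group of knots in $S^3$. We show
that $\SC$ has direct summands isomorphic to $\Z^\infty\oplus\Z_2^\infty$ lying
arbitrarily deep in its solvable filtration, and that on their free parts the
slice genus is nearly an $\ell^1$-norm. Here the slice genus $g_4(K)$ is the
least genus of a locally flat oriented surface in $B^4$ bounded by $K$.

Cochran, Orr and Teichner \cite{COT1} introduced the subgroups
$$
\dots\subset\SF_{n.5}\subset\SF_n\subset\dots\subset\SF_1\subset\SF_{0.5}
\subset\SF_0\subset\SC
$$
of $n$-solvable and $(n.5)$-solvable knots. The algebraically slice knots form
$\SF_{0.5}$, and the Casson--Gordon obstructions vanish on $\SF_{1.5}$. The main
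theorem of \cite{COT2} says that $\SF_2/\SF_{2.5}$ has infinite rank. For
general $n$, Cochran and Teichner \cite{CT} found an element of infinite order
in $\SF_n/\SF_{n.5}$, and Cochran, Harvey and Leidy found subgroups $\Z^\infty$
\cite{CHL1} and $\Z_2^\infty$ \cite{CHL3}. Further independent families appear
in \cite{CHL2,Ch2,Ja,CK}.

These theorems produce subgroups, and they do not rule out that
$\SF_n/\SF_{n.5}$ is divisible when $n\ge2$. In the smooth category, Floer
homology splits off free summands of algebraically slice knots \cite{Li2,Ho},
but those invariants are not defined on $\SC$. We know of no earlier
homomorphism $\SC\to\Z$ that is non-zero on an algebraically slice knot. Our
main result is the following.

\begin{thmA}
Let $n\ge2$. There are $n$-solvable knots $K_i$ and $K_i'$, $i\ge1$, with each
$K'_i$ of order two in $\SC$, and a homomorphism
$$
h\colon\SC\longrightarrow\Z^\infty\oplus\Z_2^\infty
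$$
which vanishes on $\SF_{n.5}$ and carries the $K_i$ and the $K_i'$ to the
standard generators of $\Z^\infty$ and $\Z_2^\infty$. Hence these knots span a
direct summand $\Z^\infty\oplus\Z_2^\infty$ of $\SF_n/\SF_{n.5}$, and also of
$\SC$.
\end{thmA}

Linear independence of the $K_i$ means that a non-trivial combination of them
has slice genus at least one. It can be strengthened to an almost sharp
estimate.

\begin{thmB}
Given $n\ge2$ and $0<\e<1$, the knots $K_i$ of Theorem~A can be chosen to have
smooth slice genus one and to satisfy
$$
g_4(L\cs a_1K_1\cs\cdots\cs a_kK_k)\ \ge\ (1-\e)\sum|a_i|
$$
for all integers $a_1,\dots,a_k$ and every $(n.5)$-solvable knot $L$.
\end{thmB}

For trivial $L$ the left side is at most $\sum|a_i|$. So for every $n$ and $g$
there is an $n$-solvable knot whose smooth and topological slice genera both
equal $g$. Cha \cite[Remark 5.6]{Ch1} asked whether the slice genus is unbounded
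on $\SF_n$. This was known for $n\le1$ \cite{Gi1,Ch1}. Cha, Miller and Powell
\cite{CMP} proved it for $n=2$ and conjectured it for all $n$.

The obstacle to Theorem~A, already noted in \cite{COT2}, is that higher-order
signatures depend on a choice of metabolizer and so do not add under connected
sum. Following an idea of Gilmer \cite{Gi2} for Casson--Gordon invariants, we
record all choices at once as a function on the Alexander module. The new step
is a cancellation theorem for linking forms equipped with such a function. Each
coordinate of $h$ counts the indecomposable factors of one isomorphism type.
The von Neumann $\rho$-invariants serve only to check that our factors can be
counted and are distinct.

The obstacle to Theorem~B is explained in \cite{CMP}. Genus bounds come from
counting generators of torsion modules, and no such count was available over the
non-commutative rings that occur at higher order. We use satellites with
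cyclotomic Alexander polynomials, which lets us keep every coefficient group
virtually nilpotent. The powers of an augmentation ideal then define a discrete
valuation, and generators can be counted over its valuation ring.

\begin{remm}
One would like to know whether $\SF_n/\SF_{n.5}$ is isomorphic to
$\Z^\infty\oplus\Z_2^\infty$ for $n\ge2$, and whether $\e=0$ is possible in
Theorem~B. We settle neither question.
\end{remm}

Toward the first question, the cancellation theorem gives a result about all
knots. The \emph{signature test}, defined in Section~\ref{app}, is the
$\rho$-invariant obstruction of \cite[Theorem 4.6]{COT1} with the condition
$P=P^\perp$ on submodules relaxed to $P\supset P^\perp$.

\begin{thmC}
For $n\ge1$, the $n$-solvable knots that pass the signature test of order $n$
form a subgroup of $\SF_n$ containing $\SF_{n.5}$. The quotient of $\SF_n$ by
this subgroup is a direct sum of copies of $\Z$ and $\Z_2$.
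\end{thmC}

In particular this test cannot detect a class that has odd order or is divisible
by every integer.

\section{Fillings and von Neumann $\rho$-invariants}\label{sec2}

Fix $n\ge1$ and put $\La=\Q[t^{\pm1}]$. For a knot $K$, let $E_K$ be the
exterior, $M_K$ the zero surgery, $\SA(K)=H_1(M_K;\La)$ the Alexander module,
and $\Bl$ the Blanchfield form, linear in the first variable. The reversed
mirror image $-K$ has the same module and the opposite form. Let $\rho_0(K)$ be
the average of the Levine--Tristram signature function over the circle. Derived
subgroups are written $\pi^{(k)}$.

\begin{defn}
A \emph{$g$-filling} of $K$ is a compact connected oriented $4$-manifold $W$,
with fundamental group $\pi$, such that $\partial W=M_K$, the map
$H_1(M_K)\to H_1(W)$ is an isomorphism, $H_2(W)$ has rank $2r+2g$ for some $r$,
and there are classes
$$
\ell_1,\dots,\ell_r\in H_2(W;\Z[\pi/\pi^{(n+1)}]),\qquad
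\ell^*_1,\dots,\ell^*_r\in H_2(W;\Z[\pi/\pi^{(n)}])
$$
with equivariant intersection numbers $\ell_i\cdot\ell_j=0$ in
$\Z[\pi/\pi^{(n+1)}]$ and $\ell_i\cdot\ell_j^*=\delta_{ij}$ in
$\Z[\pi/\pi^{(n)}]$.
\end{defn}

A knot lies in $\SF_{n.5}$ when it has an \emph{$(n.5)$-solution} \cite{COT1},
and every $(n.5)$-solution is a $0$-filling.

A \emph{coefficient system} on a filling is an epimorphism $\phi\colon\pi\to\G$
onto a non-trivial poly-(torsion-free abelian), or PTFA, group. Such a $\G$ maps
onto $\Z$, so $\phi$ is non-trivial on the meridian. The ring $\Q\G$ is an Ore
domain, with skew field of fractions $\SK=\SK_\G$. The $\rho$-invariant of
\cite{ChG} satisfies $\rho(M_K,\phi)=\sigma^{(2)}_\G(W)-\sigma(W)$. Here
$\sigma^{(2)}_\G$ is a homomorphism on the Witt group of $\SK$, bounded in
absolute value by the dimension of a form \cite[Section 5]{COT1}.

To \emph{infect} a knot $R$ by $J$ along an unknotted curve $\eta\subset E_R$ is
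to replace a tubular neighborhood of $\eta$ by $E_J$, matching the meridian of
$J$ with the longitude of $\eta$ and the longitude of $J$ with the reversed
meridian of $\eta$. We use the following facts.

\begin{enumerate}
\item[(2.2)] Gluing a $g$-filling of $K$ to a $g'$-filling of $K'$ along a
solid torus with meridional core, as in \cite[Proposition 3.1]{COT2}, gives a
$(g+g')$-filling of $K\cs K'$. The module $H_1(-;\La)$ is additive under this
operation. A concordance gives a homology cobordism of zero surgeries, which may
be attached to a filling. Both operations preserve $(n.5)$-solutions.
\item[(2.3)] If $W$ is an $(n.5)$-solution, the kernel $P_W$ of
$\SA(K)\to H_1(W;\La)$ satisfies $P_W=P_W^\perp$ \cite[Theorem 4.4]{COT1}.
\item[(2.4)] Let $K$ arise from $R$ by infection by knots $J_i$ along a trivial
link. Let $\phi$ map $\pi_1(M_K)$ to a PTFA group and kill the longitudes of the
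$J_i$. Then, for the induced homomorphisms,
$\rho(M_K,\phi)=\rho(M_R,\phi_R)+\sum\rho(M_{J_i},\phi_i)$. If $\phi_i$ has
abelian image, then $\rho(M_{J_i},\phi_i)$ is $0$ or $\rho_0(J_i)$ according as
$\phi_i$ is trivial or not \cite[Lemma 2.3]{CHL1}.
\item[(2.5)] Let $c(K)$ be $7\cdot10^7$ times the crossing number of $K$. Then
$|\rho(M_K,\phi)|\le c(K)$ for every $\phi$ \cite[Theorem 1.9]{Ch3}. Note that
$c(K\cs K')\le c(K)+c(K')$. The use of such bounds in concordance began with
\cite{CT}.
\end{enumerate}

\setcounter{thm}{5}
\begin{lem}\label{bound}
\textup{(a)} If $g_4(K\cs L)=g$ and $L\in\SF_{n.5}$, then $K$ has a $g$-filling.

\textup{(b)} For any coefficient system on a $g$-filling, $H_i(W;\SK)=0$ for
$i\ne2$ and $\dim H_2(W;\SK)=2r+2g$. If $\G^{(n+1)}=1$, then
$|\rho(M_K,\phi)|\le4g$.
\end{lem}

\begin{proof}
(a) The construction is standard (compare \cite{Ch1}). Let $K\cs L$ bound a
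surface $\Sigma\subset B^4$ of genus $g$, framed so that push-offs of its curves
are null-homologous in its exterior. Attach $V\times S^1$ to the exterior along
$\Sigma\times S^1$, where $V$ is a handlebody bounded by $\Sigma\cup D^2$. The
result has boundary $M_{K\cs L}$, first homology $\Z$ generated by the meridian,
and Euler characteristic $2g$. It is therefore a $g$-filling with $r=0$. By
(2.2) we may add an $(n.5)$-solution of $-L$ and then a concordance to $K$.

(b) By \cite[Propositions 2.9 and 2.11]{COT1}, $H_0$ and $H_1$ of both $M_K$ and
$W$ vanish with $\SK$ coefficients. Duality and the Euler characteristic give
the first claim, and show that the intersection form over $\SK$ is non-singular.

Suppose $\G^{(n+1)}=1$. In a finite free chain complex for $W$ over $\Z\G$,
consider the map $C_3\oplus\Z\G^r\to C_2$ given by $\partial_3$ and cycles
representing the $\ell_i$. By Strebel's theorem \cite{St}, its rank over $\SK$ is
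at least the rank of its augmentation. The latter is
$\operatorname{rank}_\Q\partial_3+r$, because the $\ell_i$ have duals. The ranks
of $\partial_3$ over $\Q$ and $\SK$ agree, since both homologies vanish above
degree two. Thus the $\ell_i$ span an isotropic subspace of dimension $r$ over
$\SK$, as they do over $\Q$. Both intersection forms are Witt equivalent to
forms of dimension $2g$, and the bound follows.
\end{proof}

Both of our main proofs rest on one consequence of duality. Let $\phi$ be a
coefficient system on a $g$-filling, with $\G^{(n)}=1$. Let $\SR$ be an
\emph{intermediate ring}, meaning that $\Q\G\subset\SR\subset\SK$ and $\SR$ is
closed under the involution. Let $Y\subset M_K$ be a disjoint union of knot
exteriors, on each of which $\phi$ has infinite cyclic image, and let
$j\colon Y\to W$ be the inclusion. Let $F\subset H^2(W;\SR)$ consist of the
classes that vanish on every $\ell_i$ and $\ell_i^*$.

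\begin{lem}\label{duality}
For each component $E_L$ of $Y$ we have $H_1(E_L;\SR)=\SR\otimes_\La\SA(L)$,
where $t$ acts on $\SR$ as the image of the meridian. The kernel of
$j_*\colon H_1(Y;\SR)\to H_1(W;\SR)$ embeds conjugate-linearly in
$j^*F\subset H^2(Y;\SR)$.
\end{lem}

\begin{proof}
The ring $\SR$ is torsion-free, hence flat, over $\La$. This gives the first
claim. The map $H_1(E_L;\La)\to H_1(E_L,\partial E_L;\La)$ is an isomorphism, so
by flatness the composite
$$
H_1(Y;\SR)\to H_1(M_K;\SR)\cong H^2(M_K;\SR)\to H^2(Y;\SR)\cong
H_1(Y,\partial Y;\SR)
$$
is one too. If $j_*y=0$, the image of $y$ in $H_1(M_K;\SR)$ comes from
$H_2(W,M_K;\SR)$, so its Poincar\'e dual extends over $W$. Hence $\ker j_*$
embeds in $j^*H^2(W;\SR)$.

The Poincar\'e duals of the $\ell_i$ and $\ell_i^*$ restrict to zero on $M_K$,
and their intersection matrix
$\left(\begin{smallmatrix}0&I\\I&*\end{smallmatrix}\right)$ is invertible. So
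any class in $H^2(W;\SR)$ can be moved into $F$ without changing its
restriction to $Y$.
\end{proof}

\section{Constructing $n$-solvable knots by iterated infection}\label{sec3}

A \emph{pattern} is a knot $R$ with irreducible Alexander polynomial
$\Delta\neq1$, together with a non-empty trivial link in $E_R$. The components
of the link are called \emph{axes}. Each must have linking number zero with $R$
and be non-zero in the simple module $\SA(R)=\La/\Delta$. A \emph{$0$-fold
satellite} is any knot. A \emph{$k$-fold satellite} is obtained from a pattern
by infecting along each axis by a non-empty connected sum of $(k-1)$-fold
satellites, which we call its \emph{children}. We regard this description as
part of the data. Mirror images and reverses of $k$-fold satellites are again
$k$-fold satellites.

A connected sum $K$ of $n$-fold satellites thus determines a forest. Its roots,
of depth $0$, are the summands, and its leaves have depth $n$. Each vertex $v$
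is a knot $L_v$ whose exterior $E_v$ lies in $M_K$, and vertices of equal depth
have disjoint exteriors. Let $\mu_v$ be the meridian of $L_v$. Since the winding
numbers are zero, a vertex $v$ that is not a leaf has the same Alexander module
$\La/\Delta_v$ and Blanchfield form as its pattern. This module is generated by
$\mu_u$ for any child $u$ of $v$. Since $\mu_u$ normally generates $\pi_1(E_u)$,
induction shows that $\pi_1(E_v)$ maps into $\pi_1(M_K)^{(k)}$ when $v$ has depth
$k$. If all vertices of one depth are replaced by unknots, $K$ is recovered from
the resulting knot by infection along a trivial link.

The \emph{skeleton} $L^0$ of a $k$-fold satellite $L$ is obtained by replacing
its leaves by unknots. Its \emph{weight} $w(L)$ is the sum of $\rho_0$ over its
leaves.

\begin{prop}\label{solvable}
If the leaves of an $n$-fold satellite $L$ have Arf invariant zero, then
$L\cs-L^0\in\SF_n$.
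\end{prop}

\begin{proof}
Start with the slice knot $L^0\cs-L^0$ and insert the leaves one at a time. Each
step is an infection by a knot of Arf invariant zero along a curve in the $n$th
derived subgroup. This preserves $n$-solvability \cite[Proposition 3.1]{COT2}.
\end{proof}

A \emph{cone} is a set $Z$ of non-zero elements of $\Q(t)/\La$ which is
invariant under multiplication by $\Q^\times$ and by $t^{\pm1}$. The \emph{full}
cone consists of all non-zero elements. For $x\in\SA(L)$ define
$$
w_Z(L,x)=\sum w(L_u),
$$
summed over the children $u$ of $L$ with $\Bl(\mu_u,x)\in Z$. Then
$w_Z(L,0)=0$, and $w_Z(L,x)$ is unchanged when $x$ is multiplied by a non-zero
rational number. For the full cone and $x\ne0$ it equals $w(L)$.

\begin{prop}\label{weights}
Let $L_1,\dots,L_k$ be $n$-fold satellites and let $x_i\in\SA(L_i)$. Suppose
that $K=L_1\cs\cdots\cs L_k$ has an $(n.5)$-solution $W$ with
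$x=(x_1,\dots,x_k)\in P_W$. Let $Z$ be a cone, assumed full if $n=1$. Then
$$
\Bigl|\sum_i w_Z(L_i,x_i)\Bigr|\le\sum_i c(L_i^0).
$$
\end{prop}

The proof follows the method of Cochran, Harvey and Leidy \cite{CHL1}, with the
localization they introduced in \cite{CHL2,CHL3}. We give it in full, since its
set-up is needed again in Section~\ref{sec6}.

Given a coefficient system $\phi\colon\pi\to\G$ on a filling $W$ of $K$ and an
intermediate ring $\SR$, define the \emph{refinement} $\phi'\colon\pi\to\G'$ by
dividing $\pi$ by the kernel of
$$
\ker\phi\to H_1(W;\Z\G)\to H_1(W;\SR).
$$
The group $\G'$ is an extension of $\G$ by a torsion-free abelian group, so it
is PTFA. Suppose $\G^{(k+1)}=1$ with $k<n$. Let $v$ be a vertex of depth $k$
with a child $u$. Then $\phi(\pi_1(E_v))$ is abelian, hence generated by
$\gamma_v=\phi(\mu_v)$. By Lemma~\ref{duality} we have the following.

\begin{enumerate}
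\item[(3.3)] If $\gamma_v=1$, then $\phi'(\mu_u)=1$. Otherwise $\phi'(\mu_u)$ is
the image under $j_*$ of a generator of
$H_1(E_v;\SR)=\SR/\SR\Delta_v(\gamma_v)$. In both cases, if $\phi'(\mu_u)=1$
then $\phi'(\pi_1(E_v))$ is abelian.
\end{enumerate}

\setcounter{thm}{3}
\begin{lem}\label{survive}
If in addition $W$ is a $0$-filling, then $\phi'(\mu_u)\ne1$ if and only if
$\gamma_v\ne1$ and $\Delta_v(\gamma_v)$ is not a unit of $\SR$.
\end{lem}

\begin{proof}
Assume $\gamma_v\ne1$ and $j_*=0$ on $H_1(E_v;\SR)$. By (3.3) we must show that
this module is zero, and by Lemma~\ref{duality} it suffices to show $j^*F=0$.

The $\ell_i$ and $\ell^*_i$ form a basis of $H_2(W;\SK)$ by Lemma~\ref{bound}.
So a class $\xi\in F$ dies in $H^2(W;\SK)$. It is therefore represented by an
$\SR$-valued cocycle $\delta\alpha$, where $\alpha$ is a $\SK$-valued
$1$-cochain. Over $\La$, the chain complex of $E_v$ is homotopy equivalent to
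$\La e\to\La z\oplus\La z'\to\La$, with $\partial e=\Delta_vz$ and
$\partial z=0$. The cycle $jz$ bounds over $\SR$ in $W$, so $\alpha(jz)\in\SR$.
The value of $j^*\delta\alpha$ on $e$ is $\Delta_v(\gamma_v)\alpha(jz)$. Hence
$j^*\delta\alpha$ is the coboundary of an $\SR$-valued cochain.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}]
By (2.3), the map $\Bl(-,x)\colon\SA(K)\to\Q(t)/\La$ vanishes on $P_W$. Its
target is an injective module, so it extends over $H_1(W;\La)$. Let $A$ be the
image of $\pi^{(1)}$ under the extension. We obtain a coefficient system
$\phi_1\colon\pi\to\G_1=A\rtimes\Z$. For a child $u$ of $L_i$ we have
$\phi_1(\mu_u)=\Bl(\mu_u,x_i)$, up to conjugacy.

Suppose $n\ge2$. Let $\Sigma$ be the multiplicative subset of the group ring
$\Q A$ generated by the elements $q(a)$, where $0\ne q\in\La$ and $a$ is a
non-trivial element of $A$ outside $Z$. It is invariant under conjugation and
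the involution. So the skew Laurent ring $\SR=(\Sigma^{-1}\Q A)[t^{\pm1}]$ is an
intermediate ring. If $a\notin Z$ is non-trivial, then $\Delta_u(a)$ is a unit
of $\SR$.

We claim that $\Delta_u(a)$ is not a unit if $a\in Z$. Otherwise it divides, in
$\Q A$, a product $\prod q_i(a_i)$ of generators of $\Sigma$. No $a_i$ is a
rational multiple of $a$, so some homomorphism $\lambda\colon A\to\Q$ kills $a$
and none of the $a_i$. Choose a character $\psi\colon A\to\C^\times$ sending $a$
to a root of $\Delta_u$. For generic real $s$, the character
$\psi\exp(s\lambda)$ annihilates $\Delta_u(a)$ and none of the $q_i(a_i)$. This
is a contradiction.

Let $\phi_2$ be the refinement of $\phi_1$ by $\SR$. For $2\le k<n$ let
$\phi_{k+1}$ be the refinement of $\phi_k\colon\pi\to\G_k$ by $\Q\G_k$. Then
$\G_k^{(k+1)}=1$. If $\gamma\in\G_k$ is non-trivial, then $\Q\G_k$ is free over
$\Q[\gamma^{\pm1}]$, so $\Delta_v(\gamma)$ is not a unit of $\Q\G_k$. By
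Lemma~\ref{survive}, $\phi_n$ is non-trivial on the meridian of a leaf exactly
when its ancestor $u$ of depth one has $\phi_1(\mu_u)\in Z$. This also holds
when $n=1$ and $Z$ is full.

Now Lemma~\ref{bound} and (2.4) give
$$
0=\rho(M_K,\phi_n)=\rho(M_{K^0},\phi^0)+\sum_iw_Z(L_i,x_i),
$$
where $K^0=L_1^0\cs\cdots\cs L_k^0$ and $\phi^0$ is the induced homomorphism.
Apply (2.5).
\end{proof}

\section{Counting the factors of a decorated linking form}\label{sec4}

Let $G$ be an abelian group. Let $\SR$ be a principal ideal domain with
involution, not necessarily commutative, with skew field of fractions $\SK$.
Only $\SR=\La$ is needed before the Appendix.

A \emph{decorated form} $X=(A,\beta,f)$ consists of a finitely generated torsion
$\SR$-module $A$, a non-singular hermitian form
$\beta\colon A\times A\to\SK/\SR$, and an arbitrary function $f\colon A\to G$
with $f(0)=0$. The module $A$ has finite length, and $U^{\perp\perp}=U$ for
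every submodule $U$. Isomorphisms are isometries that preserve the functions.
The sum $X\oplus X'$ carries the function $f(x)+f'(x')$, and $-X=(A,-\beta,-f)$.
We call $X$ \emph{metabolic} if $f$ vanishes on some submodule $P=P^\perp$,
called a \emph{metabolizer}. The diagonal is a metabolizer of $X\oplus-X$.

A submodule $I\subset I^\perp$ \emph{reduces} $X$ if $f(y+z)=f(y)$ for all
$y\in I^\perp$ and $z\in I$. Then $I^\perp/I$ is a decorated form, called a
\emph{reduction} of $X$. A reduction of a metabolic form is metabolic, since a
metabolizer $P$ yields the metabolizer $((P\cap I^\perp)+I)/I$. A non-zero form
is \emph{prime} if no non-zero submodule reduces it and it is not a sum of two
non-zero forms. By repeatedly splitting or reducing a summand, we can turn any
$X$ into a finite list of primes. We call such a list a \emph{factorization} of
$X$.

Put $\nabla_uf(y)=f(y+u)-f(y)$. These operators commute. We call $f$
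\emph{quadratic} if $\nabla_{u_1}\nabla_{u_2}\nabla_{u_3}f=0$ for all
$u_1,u_2,u_3$. A prime is \emph{rigid} if
\begin{enumerate}
\item[(i)] $f$ is not quadratic, and
\item[(ii)] $f$ vanishes on every submodule $I\subset I^\perp$ on which it is
additive.
\end{enumerate}
A form on a simple module is prime and satisfies (ii) automatically.

Given a prime $T$ and a factorization of $X$, define $h_T(X)$ as follows. If
$T\not\cong-T$, it is the number of factors isomorphic to $T$ minus the number
isomorphic to $-T$. If $T\cong-T$, it is the number of factors isomorphic to
$T$, taken in $\Z_2$.

\begin{prop}\label{count}
If $T$ is a rigid prime, then $h_T(X)$ does not depend on the factorization. It
is additive and vanishes on metabolic forms.
\end{prop}

The use of differences below is borrowed from the classical proof of the
Darmois--Skitovich theorem in probability.

\begin{proof}
It suffices to show that the count is zero for a list of primes
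$X_i=(A_i,\beta_i,f_i)$, $1\le i\le k$, whose sum is metabolic. Indeed, a
factorization of a metabolic form is such a list. Two factorizations of $X$, one
of them negated, make up a factorization of $X\oplus-X$, so their counts agree.
Additivity is then clear.

We use induction on $k$. We may assume $X_1\cong\pm T$, since there is nothing
to prove if no factor is of this type. Let $P$ be a metabolizer. For a set $S$
of indices, let $\pr_S$ be the projection to $A_S=\bigoplus_{i\in S}A_i$. Since
$P=P^\perp$, the submodules $\pr_SP$ and $P\cap A_S$ are each other's
annihilators in $A_S$. If $p\in P$ and $z\in P\cap A_i$, then comparing $p$ with
$p+z$ gives $f_i(p_i+z)=f_i(p_i)$. So $P\cap A_i$ reduces $X_i$, and therefore
$$
P\cap A_i=0,\qquad \pr_iP=A_i.
$$
Taking differences in the identity $\sum f_i(p_i)=0$ on $P$ gives the following.
\begin{enumerate}
\item[($*$)] Let $p^1,\dots,p^e\in P$ have first coordinates $u_1,\dots,u_e$. If
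for every $i\ge2$ some $p^j$ has $i$th coordinate zero, then
$\nabla_{u_1}\cdots\nabla_{u_e}f_1=0$ on $A_1$.
\end{enumerate}

For $S\subset\{2,\dots,k\}$, with complement $S^c$ in that set, put
$U_S=\pr_1(P\cap A_{\{1\}\cup S})$. An element $y\in A_1$ is orthogonal to $U_S$
exactly when $(y,0)\in\pr_{\{1\}\cup S}P$, that is, when $y\in U_{S^c}$. Thus
$U_{S^c}=U_S^\perp$.

\emph{Each $U_S$ is $0$ or $A_1$.} By ($*$), $\nabla_u\nabla_{u'}f_1=0$ for
$u\in U_S$ and $u'\in U_S^\perp$. Let $I=U_S\cap U_S^\perp$, so that
$I^\perp=U_S+U_S^\perp$. For $z\in I$ the function $\nabla_zf_1$ is invariant
under translation by $I^\perp$. Hence $f_1(y+z)=f_1(y)+f_1(z)$ for
$y\in I^\perp$. By (ii), $f_1$ vanishes on $I$. So $I$ reduces $X_1$, and $I=0$.
Now $A_1=U_S\oplus U_S^\perp$ and $f_1(u+u')=f_1(u)+f_1(u')$. Since $X_1$ is
prime, one of the two summands is zero.

\emph{Some $U_{\{i\}}$ equals $A_1$.} We have $U_\emptyset=0$, hence
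$U_{\{2,\dots,k\}}=A_1$. Choose $S$ minimal with $U_S=A_1$. Suppose $S$ is a
disjoint union of non-empty sets $S_1$ and $S_2$, and put $S_3=S^c$. Then
$U_{S_j}=0$, so $U_{S_j^c}=A_1$, for $j=1,2,3$. Thus there are elements
$p^j\in P$ that vanish on $S_j$ and have arbitrary first coordinates. By ($*$),
$f_1$ is quadratic, contrary to (i). So $S$ has one element, say $S=\{2\}$.

\emph{We have $X_2\cong-X_1$.} Since $P\cap A_2=0$, the module
$P\cap(A_1\oplus A_2)$ is the graph of a map $\theta\colon A_1\to A_2$. It
satisfies $\beta_2(\theta u,\theta u')=-\beta_1(u,u')$, so $\theta$ is injective
and $A_2=\theta A_1\oplus(\theta A_1)^\perp$. Given $y\in(\theta A_1)^\perp$,
choose $p\in P$ with $p_2=y$. Since $p$ is orthogonal to the graph, $p_1=0$.
Comparing $p$ with $p+(u,\theta u)$ gives
$$
f_2(\theta u+y)=-f_1(u)+f_2(y).
$$
So $-X_1$ is a summand of the prime $X_2$, and $\theta$ is an isomorphism
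$-X_1\cong X_2$.

The pair $X_1,X_2$ contributes zero to the count. The graph of $\theta$ reduces
the whole sum to $X_3\oplus\dots\oplus X_k$, which is therefore metabolic. The
induction is complete.
\end{proof}

We now attach a decorated form to every knot. A \emph{marked knot} is a pair
$(K,x)$ with $x\in\SA(K)$, taken up to homeomorphisms preserving all
orientations. Base points play no role, because a meridional twist along a
boundary-parallel torus carries $x$ to $tx$. Marked knots form a commutative
monoid under connected sum. Call $(K,x)$ \emph{null} if $K$ has an
$(n.5)$-solution $W$ with $x\in P_W$. By (2.2) the null marked knots form a
submonoid. Let $\Omega$ be the quotient, in which two marked knots are
identified if they become equal after adding a null marked knot to each.

The standard slice disk of $K\cs-K$ has exterior $E_K\times[0,1]$, in which
$(x,-x)$ dies. So $\Omega$ is a group, with $-[K,x]=[-K,-x]$. Moreover
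$[K,x]=0$ only if $(K,x)$ is null. To see this, suppose that $(S,y)$ and
$(K,x)\cs(S,y)$ are null. Then so are $(-S,-y)$ and
$(K,x)\cs(S,y)\cs(-S,-y)$. In the standard concordance from $K\cs S\cs-S$ to $K$
the class $(x,y,-y)$ is homologous to $x$. Attaching this concordance shows that
$(K,x)$ is null.

Define a decorated form over $\La$, with values in $G=\Omega$, by
$$
X(K)=(\SA(K),\Bl,f_K),\qquad f_K(x)=[K,x]-[K,0].
$$

\begin{prop}\label{hom}
For every rigid prime $T$, the function $K\mapsto h_T(X(K))$ is a homomorphism
on $\SC$ that vanishes on $\SF_{n.5}$.
\end{prop}

\begin{proof}
By construction $X(K\cs K')\cong X(K)\oplus X(K')$. If $W$ is an
$(n.5)$-solution of $K$, then $P_W$ is a metabolizer of $X(K)$ by (2.3). This
includes the case of slice knots. Apply Proposition~\ref{count}.
\end{proof}

\section{The Main Theorem}\label{sec5}

Fix $n\ge2$, a number $0<\e<1$, and an integer $b\ge24/\e$. We first describe
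the knots.

Let $D$ be the twisted Whitehead pattern whose underlying knot is a trefoil. Its
Alexander polynomial is the cyclotomic polynomial $\Phi_6$. Its axis is a
meridian of one band of a genus one Seifert surface. Since the Seifert matrix is
non-singular, the axis is non-zero in the Alexander module. Write $D(L)$ for the
result of infection by $L$, and put $\bD(L)=D(bL)$, where $bL$ is the connected
sum of $b$ copies of $L$.

Let $m_1,m_2,\dots$ be pairwise coprime integers, each a product of two distinct
primes. The polynomial $\Phi_{m_i}$ is symmetric and $\Phi_{m_i}(1)=1$. By
\cite{Ko} it is therefore the Alexander polynomial of a knot $R_i$ of unknotting
number one. In particular $|\rho_0(R_i)|\le2$. Choose a curve representing a
non-zero element of $\SA(R_i)$, and unknot it by crossing changes. With this
axis $R_i$ becomes a pattern $Q_i$. Define
$$
L_i^{\pm}=\bD^{n-1}(Q_i(\pm J_i)),\qquad K_i=L_i^+\cs-L_i^-,
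$$
where the $J_i$ are chosen as follows. The $L_i^\pm$ are $n$-fold satellites
with common skeleton $\bD^{n-1}(R_i)$ and weights $\pm w_i$, where
$w_i=b^{n-1}\rho_0(J_i)$. Put $c_i=c(\bD^{n-1}(R_i))$ and
$c_*=c(\bD^{n-1}(O))$, where $O$ is the unknot. Take $J_i$ to be a sum of an
even number of trefoils of positive signature, so many that
\begin{gather}
w_i>8c_i,\qquad w_i>w_j+2c_i+2c_j\quad\text{for }j<i,\tag{5.1}\\
\rho_0(J_i)\ge c(R_i)+2c_*+4b^{n-1}+4.\tag{5.2}
\end{gather}
By Proposition~\ref{solvable}, $K_i\in\SF_n$. The integer $b$, the patterns
$Q_i$ and condition (5.2) matter only for Theorem~B.

The knots of order two are modeled on those of \cite{Li1,CHL3}. Let $R$ be the
figure-eight knot, with irreducible Alexander polynomial $t^2-3t+1$. It is
invariant under an orientation-reversing involution $\tau$ of $S^3$ whose two
fixed points lie on $R$. Choose a curve $\eta$ representing a non-zero element
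of $\SA(R)$. Its image in $(S^3-\operatorname{Fix}\tau)/\tau$ is null-homotopic.
After crossing changes away from the image of $R$, it bounds an embedded disk
there. So we may assume that $\eta\cup\tau\eta$ is a trivial link, and we take
its components as axes.

The involution acts $\La$-linearly on $\SA(R)$, and
$\Bl(\tau\eta,\tau\eta)=-\Bl(\eta,\eta)\ne0$. Multiplication by an element of
$\Q^\times t^{\Z}$ scales $\Bl(\eta,\eta)$ by a positive number. Hence
\begin{equation}
\tau\eta\notin\Q^\times t^{\Z}\,\eta\quad\text{in }\SA(R).\tag{5.3}
\end{equation}
For $i\ge0$, form $B_i$ by infecting $R$ by $D^{n-1}(iJ)$ along $\eta$ and by its
mirror image along $\tau\eta$, symmetrically with respect to $\tau$. Then
$B_i=-B_i$, and $B_i$ is an $n$-fold satellite with skeleton $B_0$. Choose $J$ of
Arf invariant zero with $\rho_0(J)>8c(B_0)$, and put
$$
K_i'=B_i\cs-B_0\qquad(i\ge1).
$$
Then $K_i'\in\SF_n$ and $2K_i'=0$ in $\SC$.

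\begin{proof}[Proof of Theorem A]
Suppose that $\sum e_j[L_j,x_j]=0$ in $\Omega$, where the $L_j$ are $n$-fold
satellites and $e_j\in\Z$. The corresponding connected sum is null, and
$w_Z(-L,-x)=-w_Z(L,x)$. So Proposition~\ref{weights} gives
$$
\Bigl|\sum e_jw_Z(L_j,x_j)\Bigr|\le\sum|e_j|\,c(L_j^0)
$$
for every cone $Z$. We draw two conclusions for $n$-fold satellites $L$ and
$L'$.
\begin{enumerate}
\item[(a)] \emph{If $|w_Z(L,x)|>8c(L^0)$ for some $Z$ and $x$, then $X(L)$ is a
rigid prime.} The module is simple, so only (i) needs proof. If $f_L$ were
quadratic, then
$$
0=\nabla_x^3f_L(0)=[L,3x]-3[L,2x]+3[L,x]-[L,0].
$$
The corresponding sum of weights is $w_Z(L,x)$, a contradiction.
\item[(b)] \emph{If an isomorphism $X(L)\cong X(L')$ sends $x$ to $x'$, then}
$$
|w_Z(L,x)-w_Z(L',x')|\le2c(L^0)+2c((L')^0).
$$
This follows from $[L,x]-[L,0]-[L',x']+[L',0]=0$.
\end{enumerate}

Let $T_i=X(L_i^+)$ and use the full cone. By (a) and (5.1), $T_i$ is a rigid
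prime. By (b) and (5.1), it is not isomorphic to any $X(L_j^-)$, or to $T_j$ for
$j\ne i$. It is also not isomorphic to any $-X(L_j^\pm)$. Indeed, all the
$L_j^\pm$ have the Blanchfield form of the same trefoil, and an automorphism of
$\La/\Phi_6=\Q(\sqrt{-3})$ scales this form by a positive norm. Hence $h_{T_i}$
takes values in $\Z$, and
$$
h_{T_i}(K_j)=h_{T_i}(L_j^+)-h_{T_i}(L_j^-)=\delta_{ij}.
$$

Let $T_i'=X(B_i)$ for $i\ge1$. Fix $x\ne0$ in $\SA(R)$ and use the cone
$Z=\Q^\times t^\Z\,\Bl(\eta,x)$. By (5.3), $w_Z(B_i,x)=i\rho_0(J)$. For every
$x'$, the number $w_Z(B_j,x')$ is $0$ or $\pm j\rho_0(J)$. By (a), $T_i'$ is a
rigid prime. By (b), it is not isomorphic to $X(B_j)$ for any $j\ne i$,
including $j=0$. We must have $T_i'\cong-T_i'$, for otherwise $h_{T'_i}$ would
send the torsion class $B_i$ to $1\in\Z$. Hence $h_{T_i'}$ takes values in
$\Z_2$, and $h_{T_i'}(K_j')=\delta_{ij}$.

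The two families have different Alexander modules, so $h_{T_i}(K_j')=0$ and
$h_{T_i'}(K_j)=0$. A factorization is finite, so only finitely many of the
$h_{T_i}$ and $h_{T_i'}$ are non-zero on a given knot. By Proposition~\ref{hom}
they are the coordinates of a homomorphism
$h\colon\SC\to\Z^\infty\oplus\Z_2^\infty$ that kills $\SF_{n.5}$. Since
$2K_i'=0$, the knots $K_i$ and $K'_i$ define a section of $h$ with image in
$\SF_n$.
\end{proof}

\begin{remm}
The argument for the $K_i$ uses only the full cone. With $L_i^\pm=D(\pm J_i)$ it
applies to $n=1$, and shows that $\SF_1/\SF_{1.5}$ has a direct summand
$\Z^\infty$.
\end{remm}

\section{Valuations and the slice genus}\label{sec6}

We return to the setting of Lemma~\ref{duality} and choose a special
intermediate ring. Let $N$ be a normal subgroup of $\G$ of finite index $d$. The
sum $\bigoplus\SK_N\gamma\subset\SK$ over coset representatives is a domain of
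finite dimension over $\SK_N$. It is thus a skew field, and equals $\SK$. Let
$\SV\supset\Q N$ be the ring of a discrete valuation on $\SK_N$ which is
invariant under the involution and under conjugation by $\G$. Then
$$
\SR=\bigoplus_{\gamma\in\G/N}\SV\gamma
$$
is an intermediate ring, free of rank $d$ over $\SV$.

Let $\varpi\in\SV$ have least positive value. Every non-zero one-sided ideal of
$\SV$ has the form $\varpi^e\SV=\SV\varpi^e$, so $\SV$ is a local principal
ideal domain. For a finitely generated $\SV$-module $H$, let $\nu(H)$ be the
least number of generators. It equals the dimension of $H/\varpi H$ over the
residue skew field. It is additive on direct sums and subadditive in extensions.
It does not increase on passing to a submodule, to a quotient, or to
$\Ext^1_\SV(H,\SV)$.

The next inequality extends the generator counts of \cite{Gi1,Ch1,CMP}.

\begin{lem}\label{half}
Let $H$ be the image of $j_*\colon H_1(Y;\SR)\to H_1(W;\SR)$. Then
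$$
\nu(H_1(Y;\SR))\le2\nu(H)+2gd.
$$
\end{lem}

\begin{proof}
By Lemma~\ref{duality}, $\nu(H_1(Y;\SR))\le\nu(H)+\nu(j^*F)$. The projection
$\SR\to\SV$ onto the identity coset identifies $\Hom_\SR(-,\SR)$ with
$\Hom_\SV(-,\SV)$ on $\SR$-modules. So there is a universal coefficient sequence
$$
0\to\Ext^1_\SV(H_1(W;\SR),\SV)\to H^2(W;\SR)\to\Hom_\SV(H_2(W;\SR),\SV)\to0,
$$
and a compatible one for $Y$. The module $F$ contains the $\Ext$ term. The
quotient of $F$ by this term consists of the homomorphisms that kill the
$\SR$-span of the $\ell_i$ and $\ell_i^*$. That span has rank $2rd$ over $\SV$,
and $H_2(W;\SR)$ has rank $(2r+2g)d$ by Lemma~\ref{bound}. So the quotient is
free of rank $2gd$. On the $\Ext$ term, $j^*$ factors through
$\Ext^1_\SV(H,\SV)$. Hence $\nu(j^*F)\le\nu(H)+2gd$.
\end{proof}

Suppose now that $N$ is nilpotent. It is finitely generated and torsion-free.
Let $I\subset\Q N$ be the augmentation ideal. Then $\bigcap I^k=0$ \cite{Je}. The
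ring $\bigoplus I^k/I^{k+1}$ is the enveloping algebra of a Lie algebra
\cite{Qu}, hence a domain. It follows that $\val(x)=\max\{k:x\in I^k\}$ is a
valuation on $\Q N$. It extends to $\SK_N$ by $\val(xy^{-1})=\val(x)-\val(y)$,
and it is invariant because $I$ is. Write $\SR_N$ for the resulting ring $\SR$.

\begin{lem}\label{nilpotent}
Let $\gamma\in\G$ have order $k$ in $\G/N$, and let $m$ be a product of two
distinct primes.
\begin{enumerate}
\item[(a)] If $k=m$, then $\nu(\SR_N/\SR_N\Phi_m(\gamma))\ge d/3$.
\item[(b)] If $m$ does not divide $k$, then $\Phi_m(\gamma)$ is a unit of
$\SR_N$.
\item[(c)] The refinement $\G'$ of $\G$ by $\SR_N$ is virtually nilpotent, and
the kernel of $\G'\to\G$ is a finitely generated abelian group.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Every element of $N$ is congruent to $1$ modulo $\varpi$. Hence
$\SR_N/\varpi\SR_N=(\SV/\varpi\SV)\otimes_\Q\Q[\G/N]$, with right multiplication
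by $\gamma$ acting on the second factor. This action permutes the basis in $d/m$
cycles of length $m$. So the cokernel of $\Phi_m(\gamma)$ has dimension
$(d/m)\deg\Phi_m$, and $\deg\Phi_m\ge\frac12\cdot\frac23\,m$.

(b) Let $\zeta$ be a root of $\Phi_m$ and let $q$ be the minimal polynomial of
$\zeta^k\ne1$. Then $\Phi_m(t)$ divides $q(t^k)$. The element
$q(\gamma^k)\in\Q N$ has augmentation $q(1)\ne0$, so it is a unit of $\SV$.

(c) Let $A'\subset H_1(W;\SR_N)$ be the kernel. Since $\pi$ is finitely
generated and $\G$ is finitely presented, $A'$ is finitely generated over $\Z\G$,
and hence over $\Z N$. By Lemma~\ref{bound}, $H_1(W;\SR_N)$ is a finitely
generated torsion $\SV$-module. So a power of $I$ annihilates $A'$. The quotient
of $\Z N$ by a power of its augmentation ideal is finitely generated over $\Z$,
and therefore so is $A'$. Also $N$ acts nilpotently on $A'$, so the preimage of
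$N$ in $\G'$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem B]
Changing a crossing in the clasp of the outermost pattern $D$ unknots $L_i^\pm$.
So $K_i$ bounds a smoothly immersed disk with two double points of opposite
signs. Tubing them together gives a smooth surface of genus one.

Let $K=a_1K_1\cs\cdots\cs a_kK_k$ and $s=\sum|a_i|$. By Lemma~\ref{bound}(a) it
suffices to derive a contradiction from a $g$-filling $W$ of $K$ with
$g<(1-\e)s$.

The forest of $K$ has $2s$ roots. Call a vertex \emph{positive} or
\emph{negative} according to the sign of the coefficient $a_i$ from which it
comes. Positive leaves are copies of the $J_i$, and negative leaves are copies
of the $-J_i$. Each pattern in the forest has one axis. So the meridians of the
children of a vertex $v$ are all conjugate to one element $\eta_v$.

We construct, for $1\le k\le n$, a coefficient system
$\phi_k\colon\pi\to\G_k$ and a set $S_k$ of positive vertices of depth $k-1$ with
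these properties.
\begin{enumerate}
\item $\G_k$ is virtually nilpotent, and $\G_k^{(k)}$ lies in a finitely
generated abelian normal subgroup $A_k$.
\item $|S_1|\ge\e s/2$, and $|S_k|\ge s$ for $k\ge2$.
\item The elements $y_v=\phi_k(\eta_v)\in A_k$, $v\in S_k$, are
\emph{independent}: none of them has a positive multiple in the $\Z\G_k$-span of
the others.
\item $\phi_n(\eta_v)=1$ for every negative vertex $v$ of depth $n-1$.
\end{enumerate}

\emph{The first step.} Take $\G=N=\Z$, and let $\SR=\SV$ be the localization of
$\La$ at the prime $\Phi_6$. Let $\phi_1$ be the refinement, and let $A_1$ be the
kernel of $\G_1\to\Z$. It is a finitely generated $\Z[t^{\pm1}]$-module
annihilated by a power of $t^6-1$, which gives (1).

Let $Y$ be the union of the exteriors of the roots, so that
$\nu(H_1(Y;\SR))=2s$. By (3.3) the elements $\phi_1(\eta_v)$ generate the image
of $j_*$. Choose a minimal set of roots for which this remains true. Minimality
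gives independence. By Lemma~\ref{half} the set has at least $s-g>\e s$ members.
Replacing $(K,W)$ by $(-K,-W)$ if necessary, we may assume that at least half of
them are positive. These form $S_1$.

\emph{The inductive step.} Let $1\le k<n$, and write $\G=\G_k$ and $A=A_k$. For
$v\in S_k$, let $\Phi_{m(v)}$ be the Alexander polynomial of the children of
$v$. Thus $m(v)=6$ if $k<n-1$. If $k=n-1$, then $m(v)=m_i$ for some $i$ with
$a_i>0$. Put $m=\prod m(v)$. We first find a nilpotent normal subgroup $N$ of
finite index such that
\begin{enumerate}
\item[($**$)] each $y_v$ has order exactly $m(v)$ in $\G/N$, and the order of
the image of $A$ in $\G/N$ divides a power of $m$.
\end{enumerate}

Consider the submodules $U=\sum\Z\G y_v$ and $U'=\sum m(v)\Z\G y_v$ of $A$. Let
$C_v$ be the quotient of $U$ by the span of the $y_{v'}$ with $v'\ne v$. By (3),
$C_v$ is an infinite finitely generated abelian group. So $C_v/m(v)C_v$ has
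exponent exactly $m(v)$. This group is a quotient of $U/U'$ and is generated by
the conjugates of $y_v$. Hence $y_v$ has order exactly $m(v)$ in $A/U'$. For
large $e$ the same is true in the finite group $A/A'$, where $A'=U'+m^eA$.

The group $\G/A'$ is finitely generated and virtually nilpotent, hence
residually finite. So $\G$ has a normal subgroup $N_1$ of finite index with
$N_1\cap A=A'$. Let $N_0$ be any nilpotent normal subgroup of finite index. The
product $N_0A$ is nilpotent by Fitting's theorem, and $N=N_1\cap N_0A$ satisfies
($**$).

Let $\phi_{k+1}$ be the refinement of $\phi_k$ by $\SR_N$, and let $A_{k+1}$ be
the kernel of $\G_{k+1}\to\G_k$. Lemma~\ref{nilpotent}(c) gives (1). Let $Y$ be
the union of the exteriors of all children of vertices in $S_k$. There are
$b|S_k|\ge12s$ of them. By ($**$) and Lemma~\ref{nilpotent}(a),
$$
\nu(H_1(Y;\SR_N))\ge4sd.
$$
Let $S_{k+1}$ be a minimal set of these children $u$ such that the
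$\phi_{k+1}(\eta_u)$ generate the image $H$ of $j_*$ over $\SR_N$. Minimality
gives (3). Since $\nu(H)\le d\,|S_{k+1}|$, Lemma~\ref{half} gives
$|S_{k+1}|\ge2s-g\ge s$, which is (2).

For (4), let $k=n-1$ and let $u$ be a negative vertex of depth $n-1$. Its
Alexander polynomial is $\Phi_{m_j}$ with $a_j<0$, so $m_j$ is prime to $m$. The
element $\gamma_u=\phi_{n-1}(\mu_u)$ lies in $A$. By ($**$) and
Lemma~\ref{nilpotent}(b), $\Phi_{m_j}(\gamma_u)$ is a unit. So
$\phi_n(\eta_u)=1$ by (3.3). This completes the construction.

\emph{The contradiction.} There are $2sb^{n-1}$ vertices $v$ of depth $n-1$. On
each $\pi_1(E_v)$ the image of $\phi_n$ is metabelian, so $\phi_n$ kills the
longitude of $L_v$. Let $K^*$ be obtained by replacing all these vertices by
unknots. Omitting the induced homomorphisms from the notation, (2.4) gives
$$
\rho(M_K,\phi_n)=\rho(M_{K^*})+\sum_v\rho(M_{L_v}).
$$
The knot $K^*$ is a sum of $2s$ copies of $\pm\bD^{n-1}(O)$, so
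$\rho(M_{K^*})\ge-2sc_*$.

If $\phi_n(\eta_v)=1$, then $\phi_n(\pi_1(E_v))$ is abelian by (3.3). By (2.4),
$\rho(M_{L_v})$ is then $0$ or $\pm\rho_0(R_i)$ for some $i$, and so is at least
$-2$. If $\phi_n(\eta_v)\ne1$, then $v$ is positive by (4). In that case (2.4),
(2.5) and (5.2) give
$$
\rho(M_{L_v})\ge\rho_0(J_i)-c(R_i)\ge2c_*+4b^{n-1}+4.
$$
By (2) and (3), the second case occurs at least $s$ times. Therefore
$$
\rho(M_K,\phi_n)\ge-2sc_*-4sb^{n-1}+s(2c_*+4b^{n-1}+4)=4s>4g.
$$
Since $\G_n^{(n+1)}=1$, this contradicts Lemma~\ref{bound}(b).
\end{proof}

\section{Appendix: The signature test for arbitrary knots}\label{app}

We recall the universal groups of \cite[Section 3]{COT1}. Put $\G_0=\Z$. Let
$\SR_k$ be the localization of $\Q\G_k$ at the non-zero elements of
$\Q[\G_k^{(1)}]$. It is a principal ideal domain, with skew field of fractions
$\SK_k$. Put $\G_{k+1}=(\SK_k/\SR_k)\rtimes\G_k$.

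Let $M$ be a finite disjoint union of zero surgeries on knots. Let $\phi$ map
the fundamental group of each component to $\G_k$, lifting the abelianization.
The torsion module $H_1(M;\SR_k)$ carries a non-singular hermitian linking form
\cite[Theorem 2.13]{COT1}. Through the identifications
$$
H_1(M;\SR_k)\cong H^2(M;\SR_k)\cong H^1(M;\SK_k/\SR_k),
$$
each of its elements $x$ determines a lift $\phi^x$ of $\phi$ to $\G_{k+1}$, up
to conjugacy on each component \cite[Theorem 3.5]{COT1}.

\begin{defn}
For $k=n$, the pair $(M,\phi)$ \emph{passes} if $\rho(M,\phi)=0$. For $k<n$, it
passes if $H_1(M;\SR_k)$ has a submodule $P\supset P^\perp$ such that
$(M,\phi^x)$ passes for every $x\in P$. A knot $K$ \emph{passes the signature
test of order $n$} if $M_K$, with its abelianization, passes.
\end{defn}

By \cite[Theorem 4.6]{COT1}, every $(n.5)$-solvable knot passes, even with
$P=P^\perp$ at each stage. Allowing $P\supset P^\perp$ disregards the Witt
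classes of the linking forms themselves.

\begin{proof}[Proof of Theorem C]
We define invariants $\Theta_k(M,\phi)\in\R\oplus G_k$ by downward induction on
$k$, where $G_k$ is a direct sum of copies of $\Z$ and $\Z_2$. They will be
additive under disjoint union, have real coordinate $\rho(M,\phi)$, and vanish
exactly when $(M,\phi)$ passes. Begin with $\Theta_n=\rho$ and $G_n=0$.

Given $\Theta_{k+1}$, let $X$ be the linking form on $H_1(M;\SR_k)$ decorated by
$$
f(x)=\Theta_{k+1}(M,\phi^x)-\Theta_{k+1}(M,\phi^0).
$$
By (2.5) the real coordinate of $f$ is bounded, and the same then holds for the
factors of $X$. An additive function from a $\Q$-vector space to
$\R\oplus G_{k+1}$ with bounded real coordinate is zero, because $G_{k+1}$ has no
non-zero divisible subgroup. If a function $q$ with $q(0)=0$ and bounded real
coordinate is quadratic, then $q(x+y)-q(x)-q(y)$ is additive in each variable.
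It is therefore zero, and so $q$ is zero too. Hence every prime whose function
is non-zero and has bounded real coordinate is rigid.

Choose one representative $T$ from each pair $\{T,-T\}$ of isomorphism classes
of such primes, and define
$$
\Theta_k(M,\phi)=\bigl(\Theta_{k+1}(M,\phi^0),\ (h_T(X))_T\bigr).
$$
This is additive by Proposition~\ref{count}. Its real coordinate is
$\rho(M,\phi^0)=\rho(M,\phi)$, since $\phi^0$ is $\phi$ followed by an
inclusion.

We claim that all $h_T(X)$ vanish if and only if $f$ vanishes on some
$P\supset P^\perp$. If $f$ vanishes on such a $P$, the graph of
$P\to P/P^\perp$ is a metabolizer of the sum of $X$ and the negative of
$P/P^\perp$, the latter decorated by zero. So all $h_T(X)$ vanish. Conversely, if
they vanish, a factorization of $X$ consists of pairs $T,-T$ and of primes
decorated by zero. Take the diagonal of each pair and the whole of each
remaining prime. The preimage of their sum under the reductions is the required
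$P$. It follows that $\Theta_k(M,\phi)=0$ exactly when $(M,\phi)$ passes, and the
induction is complete.

Put $\Theta(K)=\Theta_0(M_K,\text{abelianization})$. To see that $\Theta$ is
additive, let $C$ be the standard cobordism with boundary
$M_{K\cs K'}\amalg M_{-K}\amalg M_{-K'}$ \cite[Section 4]{COT2}. Its signature is
zero. For any lift $\psi\colon\pi_1(C)\to\G_k$ of the abelianization,
$H_*(C;\SK_k)=0$ \cite[Lemma 4.2]{COT2}. Let $P$ be the kernel of
$H_1(\partial C;\SR_k)\to H_1(C;\SR_k)$. By duality, $P$ corresponds to the image
of
$$
H^2(C;\SR_k)\cong H^1(C;\SK_k/\SR_k)\longrightarrow H^1(\partial C;\SK_k/\SR_k).
$$
So the lift determined by any $x\in P$ extends over $C$. Since $\SK_k/\SR_k$ is
injective, this image also consists of exactly the homomorphisms
$H_1(\partial C;\SR_k)\to\SK_k/\SR_k$ that kill $P$. Hence $P=P^\perp$. For
$k=n$ we have $\rho(\partial C,\psi)=0$. By downward induction $\partial C$
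passes, so
$$
\Theta(K\cs K')+\Theta(-K)+\Theta(-K')=0.
$$
Taking $K'$ trivial gives $\Theta(-K)=-\Theta(K)$, and additivity follows.

Thus $\Theta$ is a homomorphism $\SC\to\R\oplus G_0$. Its kernel consists of the
knots that pass the test, and contains $\SF_{n.5}$. Its real coordinate is
$\rho_0$, which vanishes on $\SF_n$ for $n\ge1$. So $\Theta(\SF_n)$ is a subgroup
of $G_0$. Its torsion subgroup has exponent at most two, and the quotient by the
torsion is free. The theorem follows.
\end{proof}

\begin{thebibliography}{COT2}

\bibitem[Ch1]{Ch1} J. C. Cha, \emph{Topological minimal genus and
$L^2$-signatures}, Algebr. Geom. Topol. 8 (2008), 885--909.

\bibitem[Ch2]{Ch2} J. C. Cha, \emph{Amenable $L^2$-theoretic methods and knot
concordance}, Int. Math. Res. Not. (2014), 4768--4803.

\bibitem[Ch3]{Ch3} J. C. Cha, \emph{A topological approach to Cheeger--Gromov
universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. 69
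(2016), 1154--1209.

\bibitem[CK]{CK} J. C. Cha and T. Kim, \emph{Iterated satellite operators on the
knot concordance group}, arXiv:2402.04629.

\bibitem[CMP]{CMP} J. C. Cha, A. N. Miller and M. Powell, \emph{Two-solvable and
two-bipolar knots with large four-genera}, Math. Res. Lett. 28 (2021), 331--382.

\bibitem[ChG]{ChG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann
dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds},
J. Differential Geom. 21 (1985), 1--34.

\bibitem[CHL1]{CHL1} T. D. Cochran, S. Harvey and C. Leidy, \emph{Knot
concordance and higher-order Blanchfield duality}, Geom. Topol. 13 (2009),
1419--1482.

\bibitem[CHL2]{CHL2} T. D. Cochran, S. Harvey and C. Leidy, \emph{Primary
decomposition and the fractal nature of knot concordance}, Math. Ann. 351
(2011), 443--508.

\bibitem[CHL3]{CHL3} T. D. Cochran, S. Harvey and C. Leidy, \emph{2-torsion in
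the $n$-solvable filtration of the knot concordance group}, Proc. London Math.
Soc. 102 (2011), 257--290.

\bibitem[COT1]{COT1} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Knot
concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003),
433--519.

\bibitem[COT2]{COT2} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Structure
in the classical knot concordance group}, Comment. Math. Helv. 79 (2004),
105--123.

\bibitem[CT]{CT} T. D. Cochran and P. Teichner, \emph{Knot concordance and von
Neumann $\rho$-invariants}, Duke Math. J. 137 (2007), 337--379.

\bibitem[Gi1]{Gi1} P. M. Gilmer, \emph{On the slice genus of knots}, Invent.
Math. 66 (1982), 191--197.

\bibitem[Gi2]{Gi2} P. M. Gilmer, \emph{Slice knots in $S^3$}, Quart. J. Math.
Oxford 34 (1983), 305--322.

\bibitem[Ho]{Ho} J. Hom, \emph{An infinite-rank summand of topologically slice
knots}, Geom. Topol. 19 (2015), 1063--1110.

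\bibitem[Ja]{Ja} H. J. Jang, \emph{2-torsion in the grope and solvable
filtrations of knots}, arXiv:1502.04436.

\bibitem[Je]{Je} S. A. Jennings, \emph{The group ring of a class of infinite
nilpotent groups}, Canad. J. Math. 7 (1955), 169--187.

\bibitem[Ko]{Ko} H. Kondo, \emph{Knots of unknotting number 1 and their
Alexander polynomials}, Osaka J. Math. 16 (1979), 551--559.

\bibitem[Li1]{Li1} C. Livingston, \emph{Order 2 algebraically slice knots},
Geom. Topol. Monogr. 2 (1999), 335--342.

\bibitem[Li2]{Li2} C. Livingston, \emph{Splitting the concordance group of
algebraically slice knots}, Geom. Topol. 7 (2003), 641--643.

\bibitem[Qu]{Qu} D. Quillen, \emph{On the associated graded ring of a group
ring}, J. Algebra 10 (1968), 411--418.

\bibitem[St]{St} R. Strebel, \emph{Homological methods applied to the derived
series of groups}, Comment. Math. Helv. 49 (1974), 302--332.

\end{thebibliography}

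\end{document}
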